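\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diag}{diag}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Ot}{\widetilde O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fa}{\mathfrak a}
\newcommand{\bg}{\mathbf g}
\newcommand{\sT}{\mathsf T}

\begin{document}

\title[Quadratic $L$-functions in short windows]{Computing quadratic Dirichlet $L$-functions in short windows and one at a time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We tabulate $L(1/2+it,\chi)$ for all quadratic characters with conductor in $[Q,Q+\Delta)$ in time $\Delta+Q^{3/5}$, up to logarithmic factors. This is optimal for $\Delta\ge Q^{3/5}$, where previously a dyadic window was needed. A second algorithm, which calls the recent subexponential method for contracting Boolean tensor networks, computes a single value of conductor $q$ in time $(q(|t|+2))^{o(1)}$. It gives the optimal exponent for windows of every length.
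\end{abstract}

\maketitle

\section{Introduction}

Let $D$ be a fundamental discriminant, $\chi=\left(\frac{D}{\cdot}\right)$ the associated real primitive character, $q=|D|$ its conductor, and $t$ a real number. We study the cost of computing $L(1/2+it,\chi)$ to within $\epsilon$ for all $\chi$ with $q\in[Q,Q+\Delta)$. The approximate functional equation spends $Q^{1/2+o(1)}$ time on each character. Hiary \cite{hiary} showed that $O(d(q)\log(Q/\epsilon))$ operations per character suffice, $d$ being the divisor function, after a precomputation of $O(Q\log^4(Q/\epsilon))$ operations. This is optimal up to logarithms when $\Delta\asymp Q$. He asked for optimal performance on shorter windows, perhaps as short as $\sqrt Q$, and for an algorithm that is uniform in $q$ and $t$ \cite[\S7]{hiary}.

Our algorithms are deterministic. Time is measured in bit operations on a random access machine, and the binary digits of $t$ are read as needed.

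\begin{theorem}\label{window}
There are an absolute constant $A$ and, for each $t$, a constant $A_t$ with the following property. For integers $Q\ge16$ and $1\le\Delta\le Q$, and for $0<\epsilon<1/2$, the values $L(1/2+it,\chi)$ for all primitive quadratic $\chi$ with conductor in $[Q,Q+\Delta)$ can be tabulated to within $\epsilon$ using at most
\[
A_t\,(\Delta+Q^{3/5})\log^A(Q/\epsilon)
\]
bit operations and bits of storage.
\end{theorem}

For large $Q$, a window with $\Delta\ge Q^{3/5}$ contains $\gg\Delta$ conductors. So the cost per value is poly-logarithmic in this range, and the theorem is optimal up to logarithms. It saves a power of $Q$ over both earlier methods whenever $\Delta=Q^\theta$ with $1/10<\theta<1$. Its proof needs only classical tools.

The second theorem dispenses with the window. It depends on the tensor contraction theorem in a recent preprint of OpenAI \cite{openai}, quoted below as Theorem~\ref{contraction}.

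\begin{theorem}\label{single}
There is an absolute constant $A$ with the following property. For any real primitive $\chi$ of conductor $q\ge1$, any real $t$, and $0<\epsilon<1/2$, the value $L(1/2+it,\chi)$ can be computed to within $\epsilon$ using at most
\[
\exp\left(\frac{A\log q_*}{(\log\log q_*)^{1/2}}+\frac{A\log\tau}{(\log\log\tau)^{1/4}}\right)\log^A(2/\epsilon)
\]
bit operations, where $q_*=q+16$ and $\tau=|t|+16$. No precomputation is required.
\end{theorem}

\begin{corollary}\label{all}
For every $1\le\Delta\le Q$, the table in Theorem~\ref{window} can be computed in $\ll_t\Delta\,Q^{O(1/\sqrt{\log\log Q})}\log^{O(1)}(2/\epsilon)$ bit operations.
\end{corollary}

Thus the cost per value is $Q^{o(1)}$ at $\Delta=\sqrt Q$, and even at $\Delta=1$. This answers both of Hiary's questions if factors $Q^{o(1)}$ and $\tau^{o(1)}$ are allowed. We do not obtain a poly-logarithmic cost per value below $\Delta=Q^{3/5}$; see Section~\ref{improvements}. The case $q=1$ of Theorem~\ref{single} evaluates $\zeta(1/2+it)$ in time $\tau^{o(1)}$, to be compared with $\tau^{4/13+o(1)}$ in \cite{hiary-zeta}.

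The proof of Theorem~\ref{window} starts as in \cite{hiary}. Gauss sums turn the main sum into an exponential sum over about $Q$ fractions, to which one would apply a fast multiple evaluation method \cite{os,dr}. We never list these fractions. We group them into about $P$ Farey arcs of length at most $1/P$. By repeated reciprocity, a tool suggested in \cite[\S7]{hiary}, the sums over the arcs are values of a few fixed functions, each oscillating at frequency $M=Q/P$. The argument of these functions is the pair of denominators that determines the arc, so it runs over a two-dimensional grid. We evaluate on the whole grid in time about $P+M^{3/2}$, and $P=Q^{3/5}$ balances the two terms.

The idea of sharing work among pieces of a long horocycle is due to Vishe \cite{vishe}, who computed the $n$-th Fourier coefficient of a cusp form in time $n^{7/8+o(1)}$. Our grid evaluation combines the butterfly scheme \cite{mb,cdy09} with a linearization of the phase of the kind used in \cite{cdy07}.

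For Theorem~\ref{single} we reduce the $L$-value to counting solutions of small systems of integer equations. Such reductions have followed quickly on the refutation of the exponential time hypothesis \cite{openai,claude}. Ye \cite{ye} finds the least prime in a progression in subpolynomial time. He also reports work of Ni on $\pi(x)$ and on a general class of arithmetic sums, and lists a manuscript on class numbers. We know these last two works only through \cite{ye}. For bounded $t$ our reduction is in the same spirit, and the multiplication network of linear size in Lemma~\ref{count} is known \cite[\S5]{ye}. What we add is the treatment of $L$-values on the critical line, at any height and with poly-logarithmic dependence on $1/\epsilon$.

Sections \ref{main sum}--\ref{grid} prepare the proof of Theorem~\ref{window}, which is given in Section~\ref{proof window}. Sections \ref{counting} and \ref{proof single} prove Theorem~\ref{single} and its corollary. Section~\ref{improvements} describes what remains open, and the auxiliary lemmas are collected in Section~\ref{lemmas}.

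\section{The main sum}\label{main sum}

Write $s=1/2+it$ and $e(x)=e^{2\pi ix}$. Until the end of Section~\ref{proof window}, implied constants may depend on $t$. We put $\cL=\log(Q/\epsilon)$ and write $\Ot(X)$ for $O(X\cL^{O(1)})$, with an absolute exponent. An error is \emph{negligible} if it is at most $(\epsilon/Q)^{A'}$ for a constant $A'$ that we may take as large as we wish.

We fix the sign of $D$ and its residue modulo $4$, treating the four cases in turn. Thus
\[
D=\pm q,\qquad q=Q+h,\qquad 0\le h<\Delta,\qquad D\equiv\mu \pmod 4,\qquad \mu\in\{0,1\}.
\]
Let $\fa=0$ if $D>0$ and $\fa=1$ if $D<0$. Splitting the theta integral at $1$ \cite[Ch.~9]{davenport} gives
\begin{equation}\label{afe}
\Lambda(D):=\Big(\frac q\pi\Big)^{(s+\fa)/2}\Gamma\Big(\frac{s+\fa}2\Big)L(s,\chi)=\sum_{n\ge1}\chi(n)n^{\fa}H(\pi n^2/q),
\end{equation}
where
\[
H(w)=\int_1^\infty e^{-wy}\big(y^{(s+\fa)/2}+y^{(1-s+\fa)/2}\big)\frac{dy}y,\qquad |H(w)|\le\frac{2e^{-\re w}}{\re w}\quad(\re w>0).
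\]
The factor multiplying $L(s,\chi)$ has modulus $\gg1$. So it is enough to compute $\Lambda(D)$ with negligible error.

For coprime positive integers $a,c$, define the Gauss sums
\[
g_\nu(a,c)=\frac1{\sqrt c}\sum_{y\bmod c}e\Big(\frac{a(2y+\nu)^2}{4c}\Big)\quad(\nu=0,1),\qquad \bg(a,c)=\begin{pmatrix}g_0(a,c)\\ g_1(a,c)\end{pmatrix}.
\]
Lemma~\ref{character} expresses $\chi(n)$ in terms of these, with no coprimality condition between $n$ and $q$. Inserting it into \eqref{afe}, we obtain
\begin{equation}\label{fractions}
\Lambda(D)=\sum_{\substack{1\le a\le c\\ (a,c)=1}}\frac{W(c,q)}{\sqrt c}\,g_\mu(a,c)\,e\Big(-\frac{aD}{4c}\Big),
\end{equation}
where
\[
W(c,q)=\sum_{r\ge1}(cr^2)^{\fa}H(\pi c^2r^4/q).
\]
For complex $c,q$ with $|c|\ge1/2$, $0<|q|\le3Q$ and $|\arg c|,|\arg q|<1/4$, we have $\re(\pi c^2/q)\ge|c|^2/2Q$. Hence $W$ is holomorphic there, and
\begin{equation}\label{W bound}
W(c,q)\ll Q\,e^{-|c|^2/2Q}.
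\end{equation}
Let $N$ be a large constant multiple of $\sqrt{Q\cL}$. By \eqref{W bound}, the absolute values of the terms of \eqref{fractions} with $c>N$ have negligible sum. We may therefore discard any subset of these terms.

A value of $W$ at a real point with $c\ge1$ and $Q\le q\le2Q$ needs $\Ot(Q^{1/4})$ values of the incomplete gamma function. It thus takes $\Ot(Q^{1/4})$ time. Only $\Ot(1)$ values of $W$ will be used.

\section{Farey arcs}\label{farey}

Let $\sT=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $\sT'=\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$ act on pairs, viewed as column vectors. By the subtractive Euclidean algorithm, each coprime pair $(u,v)$ of positive integers is the image of $(1,1)$ under exactly one word in $\sT,\sT'$. The word begins with $\sT$ if $u>v$ and with $\sT'$ if $u<v$. So reduced fractions $a/c\in(0,1)$ correspond to words that begin with $\sT'$. We call these words \emph{nodes}, and write them as
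\[
\gamma=\begin{pmatrix}a_0&a_1\\c_0&c_1\end{pmatrix},\qquad a_0c_1-a_1c_0=1.
\]
Appending $\sT$ changes the bottom row to $(c_0,c_0+c_1)$, and appending $\sT'$ changes it to $(c_0+c_1,c_1)$. Hence each coprime pair of positive integers is the bottom row of exactly one node, and $c_0c_1$ increases when a letter is appended.

If $(a,c)=\gamma(u,v)$, then $c=c_0u+c_1v$ and
\begin{equation}\label{offset}
\frac ac=\frac{a_0}{c_0}-\frac v{c_0c}=\frac{a_1}{c_1}+\frac u{c_1c}.
\end{equation}
Moreover, Lemma~\ref{reciprocity} gives
\begin{equation}\label{cocycle}
\bg(a,c)=\rho(\gamma)\,\bg(u,v),
\end{equation}
where the unitary matrix $\rho(\gamma)$ does not depend on $(u,v)$.

Put
\[
P=\max\{\Delta,\lceil Q^{3/5}\rceil\},\qquad M=Q/P\ge1,
\]
and call a node \emph{small} if $c_0c_1<P$. There are $O(P\log P)$ small nodes. Given a reduced fraction in $(0,1)$, take the longest initial segment $\gamma$ of its word that is a small node. This shows that $(a,c)$ has exactly one representation $\gamma(u,v)$, with $\gamma$ small and $u,v$ coprime and positive, of one of the following types:
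\begin{enumerate}[(i)]
\item $u=v=1$;
\item $u>v$ and $c_0(c_0+c_1)\ge P$;
\item $v>u$ and $c_1(c_0+c_1)\ge P$.
\end{enumerate}
Within each type, the conditions on $\gamma$ and on $(u,v)$ are independent of each other.

Divide the terms of type (ii) into boxes
\[
c_0\in[C_0,2C_0),\quad c_1\in[C_1,2C_1),\quad u\in[U,2U),\quad v\in[V,2V),
\]
where $C_0,C_1,U,V$ are powers of $2$. Let $X=C_0U+C_1V$, so that $X\le c<4X$ in the box. We discard the boxes with $X>N$. A nonempty box satisfies $C_0C_1<P\le4C_0(C_0+C_1)$ and $V\le U$, and we keep only boxes that obey these inequalities. There remain $O(\log^4N)$ boxes. In each of them $X\ge C_0U$ and $X\ge(C_0+C_1)V$, so
\begin{equation}\label{box}
C_0C_1<P,\qquad UV\le\frac{4N^2}P,\qquad \frac V{C_0X}\le\frac4P.
\end{equation}

\section{Multiple evaluations on a grid}\label{grid}

Let $\phi(x,y)$ be real for $x\in[0,1]$ and $y\in[0,1]^2$. Suppose that it is holomorphic and bounded by a fixed constant in a fixed complex neighborhood of this cube. In this section an \emph{operation} is an arithmetic operation or an evaluation of an elementary function, of $\phi$, or of $\nabla_y\phi$.

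\begin{proposition}\label{multi}
Let $M\ge1$, $x_1,\dots,x_K\in[0,1]$, $b_1,\dots,b_K\in\mathbb C$ and $0<\eta<1/2$. Let $\cY$ be a product of two finite arithmetic progressions in $[0,1)$. Then
\[
F(y)=\sum_{k=1}^Kb_k\,e(M\phi(x_k,y))
\]
can be computed to within $\eta\sum|b_k|$ for all $y\in\cY$ using
\[
\ll(K+|\cY|+M^{3/2})\log^{O(1)}(2KM|\cY|/\eta)
\]
operations.
\end{proposition}

\begin{proof}
After rescaling $\phi$ we may assume $M=4^m$ with $m\ge0$ an integer. Call the term $b\,e(M\phi(x,y))$ a \emph{source} at $x$ of mass $|b|$. Let $p$ be a large constant multiple of $\log^2(2M/\eta)$, rounded to an integer.

For $0\le j\le m$, partition $[0,1)^2$ into half-open squares $B$ of side $2^{-j}$, and divide $[0,1]$ into intervals $I$ of length $2^j/M$. Let $y_B$ be a corner of $B$ and $x_I$ an endpoint of $I$. By Cauchy's estimates, $\partial_x\nabla_y\phi$ is bounded near the cube. So if $y\in B$, and $x$ is complex and within a small fixed multiple of $|I|$ from $I$, then
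\[
M\big(\phi(x,y)-\phi(x,y_B)-\phi(x_I,y)+\phi(x_I,y_B)\big)\ll M|I|2^{-j}=1.
\]
The last two terms on the left are real. Hence $e(M\phi(x,y)-M\phi(x,y_B))$ is bounded for such $x$. Apply Lemma~\ref{interpolation} to this function of $x$, with nodes $z_1,\dots,z_p\in I$ and Lagrange polynomials $\ell_1,\dots,\ell_p$. For $x\in I$ and $y\in B$ we get
\begin{multline}\label{replace}
e(M\phi(x,y))=\sum_{n=1}^p\ell_n(x)\,e\big(M\phi(x,y_B)-M\phi(z_n,y_B)\big)\,e(M\phi(z_n,y))\\+O(e^{-\kappa p}),
\end{multline}
where $\kappa>0$ is fixed. Thus, for $y\in B$, a source in $I$ can be replaced by sources at the $p$ nodes of $I$. This multiplies the mass by at most $p$.

We now attach to each square of level $j$ a list of $pM/2^j$ sources that represents $F$ on that square. At level $0$, apply \eqref{replace} to the $K$ given sources and add up the coefficients at each node. For a square of level $j\ge1$, do the same to the list of its parent. The cost is
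\[
\ll p^{O(1)}\Big(K+\sum_{j=0}^m4^j\frac M{2^j}\Big)\ll p^{O(1)}(K+M^{3/2}).
\]
Every list has total mass at most $p^{m+1}\sum|b_k|$, and the accumulated error is $\ll(m+1)p^{m+1}e^{-\kappa p}\sum|b_k|$.

At level $m$ there are $M$ squares of side $M^{-1/2}$, each with $p\sqrt M$ sources. For such a square $B$ and a source at $x$, write
\[
M\phi(x,y)=M\phi(x,y_B)+M\nabla_y\phi(x,y_B)\cdot(y-y_B)+\omega(x,y).
\]
Then $\omega(x,y)\ll M|y-y_B|^2\ll1$ for complex $y$ within a small fixed multiple of $M^{-1/2}$ from $B$. Interpolate $e(\omega(x,y))$ in $y$ at $p^2$ nodes of $B$, by Lemma~\ref{interpolation}. This adds an error $\ll p^{m+1}e^{-\kappa p}\sum|b_k|$, after decreasing $\kappa$ if necessary. It expresses $F$ on $B$ as a sum of $p^2$ terms. Each is a known polynomial in $y$ times an exponential sum with $p\sqrt M$ phases that are \emph{linear} in $y$.

If $\cY\cap B$ is nonempty, it is a product of two arithmetic progressions. So Lemma~\ref{nufft} evaluates these exponential sums on $\cY\cap B$, to any accuracy $e^{-O(p)}$ relative to the mass, in $\sqrt M+|\cY\cap B|$ operations up to logarithmic factors. Summing over $B$ gives $M^{3/2}+|\cY|$. By the choice of $p$, the total error is at most $\eta\sum|b_k|$.
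\end{proof}

\section{Proof of Theorem~\ref{window}}\label{proof window}

\begin{proof}
Sieving by squares finds the fundamental discriminants in the window in $\Ot(\Delta+\sqrt Q)$ time. We evaluate the right side of \eqref{fractions} for all $0\le h<\Delta$, and keep the values that belong to these discriminants.

Consider one box of terms of type (ii). By \eqref{offset} and \eqref{cocycle}, the term of \eqref{fractions} indexed by $\gamma$ and $(u,v)$ equals
\begin{equation}\label{term}
e\Big(\mp\frac{(Q+h)a_0}{4c_0}\Big)\sum_{\nu=0}^1\rho(\gamma)_{\mu\nu}\,g_\nu(u,v)\,e\Big(\pm\frac{Qv}{4c_0c}\Big)\,\Psi,
\end{equation}
where $c=c_0u+c_1v$ and
\[
\Psi=\frac{W(c,Q+h)}{\sqrt c}\,e\Big(\pm\frac{hv}{4c_0c}\Big).
\]
Regard $\Psi$ as a function of
\[
(y_0,y_1,x_0,x_1,z)=\Big(\frac{c_0}{C_0},\frac{c_1}{C_1},\frac uU,\frac vV,\frac h\Delta\Big)\in[1,2]^4\times[0,1].
\]
With $\lambda=C_0U/X\in(0,1)$, we have $c=X(\lambda x_0y_0+(1-\lambda)x_1y_1)$. Let each variable move by at most $1/100$ into the complex plane. Then $|c|\ge X/2$, and $(c,Q+h)$ stays in the region where \eqref{W bound} holds. Also $hv/(c_0c)\ll\Delta/P\le1$ by \eqref{box}. So $\Psi$ is holomorphic and $O(Q)$ in this neighborhood. By Lemma~\ref{interpolation} with $O(\cL)$ nodes in each variable,
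\[
\Psi=\sum_j\alpha_j(c_0,c_1)\,\beta_j(u,v)\,\theta_j(h)
\]
up to a negligible error. There are $\Ot(1)$ indices $j$. Once $\Ot(1)$ values of $W$ are known, each factor is computable in $\Ot(1)$ time and has size $\Ot(Q)$. The box has $O(N^2)$ terms, so the error remains negligible after summation.

For each $j$ and $\nu$ we need the sums
\[
F_{j,\nu}(c_0,c_1)=\sum_{u,v}\beta_j(u,v)\,g_\nu(u,v)\,e\Big(\pm\frac{Qv}{4c_0c}\Big),
\]
taken over the coprime pairs $u>v$ in the box. The set of pairs does not depend on $(c_0,c_1)$, and we compute $F_{j,\nu}$ at all integer points of $[C_0,2C_0)\times[C_1,2C_1)$. The phase depends on $(u,v)$ only through $x=x_1/x_0\in[1/2,2]$. Indeed,
\[
\frac{Qv}{4c_0c}=M\phi(x,y_0,y_1),\qquad \phi=\frac{PV}{4C_0X}\cdot\frac{x}{y_0(\lambda y_0+(1-\lambda)xy_1)}.
\]
The first factor of $\phi$ is at most $1$ by \eqref{box}. So $\phi$ is holomorphic and bounded near $[1/2,2]\times[1,2]^2$, uniformly over all boxes. After an affine change of variables, Proposition~\ref{multi} applies with $K\le UV$ and $|\cY|=C_0C_1$. The coefficients $g_\nu(u,v)$ come from Lemma~\ref{reciprocity}. By \eqref{box}, we obtain all the $F_{j,\nu}$ with negligible error in
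\begin{equation}\label{cost}
\Ot\big(N^2/P+P+M^{3/2}\big)=\Ot(P)
\end{equation}
operations, since $N^2=\Ot(Q)$ and $M\le Q^{2/5}$.

By \eqref{term}, the contribution of the box to $\Lambda(D)$ is, up to a negligible error,
\[
\sum_j\theta_j(h)\sum_\gamma b_j(\gamma)\,e\Big(\mp\frac{ha_0}{4c_0}\Big),
\]
where $\gamma$ runs over the nodes of type (ii) in the box, and
\[
b_j(\gamma)=\alpha_j(c_0,c_1)\,e\Big(\mp\frac{Qa_0}{4c_0}\Big)\sum_\nu\rho(\gamma)_{\mu\nu}F_{j,\nu}(c_0,c_1).
\]
There are fewer than $P$ such nodes. The Euclidean algorithm recovers each of them from its bottom row, and Lemma~\ref{reciprocity} gives $\rho(\gamma)$, in $\Ot(1)$ time. Lemma~\ref{nufft} now evaluates the sums over $\gamma$ for all $0\le h<\Delta$ in $\Ot(P)$ operations. Since there are $\Ot(1)$ boxes, this disposes of type (ii).

For type (iii), exchange the roles of $(a_0,c_0,u)$ and $(a_1,c_1,v)$ and use the second equality in \eqref{offset}. Apart from the sign of the offset, the argument is unchanged.

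There remain $1/1$ and the $O(P\log P)$ fractions of type (i), which we list explicitly. Discard those with $c>N$, and group the others by $c\in[X,2X)$ with $X$ a power of $2$. In each group, separate $c$ from $h$ in $W(c,Q+h)/\sqrt c$ by Lemma~\ref{interpolation}, and apply Lemma~\ref{nufft}. This also takes $\Ot(P)$ operations.

Finally, we account for rounding. The computation applies $\Ot(1)$ linear maps in succession, where each level in Proposition~\ref{multi} and each layer of a fast Fourier transform counts as one map. Their dimensions and entries, and the initial data, are at most $\exp(\Ot(1))$ in size. So a rounding error is amplified by at most $\exp(\Ot(1))$, and it suffices to work with numbers of $\Ot(1)$ bits. Each operation then costs $\Ot(1)$ bit operations. The total time and storage are $\Ot(P)=\Ot(\Delta+Q^{3/5})$.
\end{proof}

\section{Counting and moments}\label{counting}

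A \emph{Boolean tensor network} is a finite bipartite multigraph in which each vertex carries a $\{0,1\}$-valued function of the bits on its incident edges. Its \emph{value} is the number of assignments of bits to the edges for which every vertex function equals $1$.

\begin{theorem}[OpenAI {\cite[Theorem D.1]{openai}}]\label{contraction}
Fix $C>0$. Suppose that a Boolean tensor network has at most $Cn$ vertices and edges, where $n\ge2$, and maximum degree at most $\lceil n^{9/10}\rceil$. Suppose that it has a description of length $n^{O(1)}$ from which a fixed algorithm evaluates each vertex function in time $n^{O(1)}$. Then its value can be computed deterministically in $2^{O(n/\sqrt{\log n})}$ bit operations.
\end{theorem}

We follow the formulation in \cite[Oracle 2]{ye}; see also \cite{ss}. It gives the value modulo a power of $2$ with $O(n)$ bits, which determines the value because that is at most $2^{Cn}$.

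Put $f(n)=n/\sqrt{\log(n+2)}$. This function is increasing, and it is subadditive because $f(n)/n$ decreases.

A \emph{program} consists of nonnegative integer inputs and a list of steps. A step writes an integer constant, adds, subtracts or multiplies two earlier values, applies $x\mapsto\lfloor x/2^m\rfloor$ to an earlier value, or tests an equality or inequality between two earlier values. Each input and each value has a prescribed bit length. Values are stored in two's complement, and overflow is discarded. An assignment of the inputs is \emph{accepted} if all tests succeed. The \emph{size} of the program is the total length of the inputs plus the sum, over all steps, of the lengths of the operands and the result.

Lemma~\ref{count} deduces from Theorem~\ref{contraction} that the accepted assignments of a program of size $n$ can be counted in time $2^{O(f(n))}$. We need to sum weights of high precision over these assignments. Computing such weights inside the program would make it too large, so we use residues instead.

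\begin{proposition}\label{moments}
Let $w_1,w_2,w_3$ be values or inputs of a program of size $n$, and let $E\ge2$. Let $R$ be a polynomial of degree at most $E$ whose coefficients have dyadic rational real and imaginary parts of at most $E$ bits. Then the sum of $R(w_1,w_2,w_3)$ over the accepted assignments can be computed exactly in $2^{O(f(n))}E^{O(1)}$ bit operations.
\end{proposition}

\begin{proof}
It suffices to treat a monomial. Its sum is an integer of absolute value at most $2^{n(E+1)}$. By Chebyshev's bound and the Chinese remainder theorem, this integer is determined by its residues modulo the primes $p\ll nE$. Its residue modulo $p$ is determined by the numbers of accepted assignments with $w_j\equiv r_j\pmod p$ for $j=1,2,3$, as the $r_j$ run over $0,\dots,p-1$.

To impose these congruences, add inputs $z_j$ and the tests $w_j+p2^n=r_j+pz_j$. The input $z_j$ is unique when it exists, and the new program has size $O(n+\log p)$. By Lemma~\ref{count} and subadditivity, each count takes time $2^{O(f(n))}p^{O(1)}$. There are $(nE)^{O(1)}$ counts in all.
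\end{proof}

\section{Proof of Theorem~\ref{single}}\label{proof single}

\begin{proof}
In this section all constants are absolute, and $\cL=\log(q\tau/\epsilon)$. Let $K$ be an integer that is a large constant multiple of $\cL$ up to rounding, and let $N=q\lceil\tau+2K\rceil$. In terms of the Hurwitz zeta function,
\[
L(s,\chi)=\sum_{a\le N}\chi(a)a^{-s}+q^{-s}\sum_{N<a\le N+q}\chi(a)\zeta(s,a/q).
\]
For $x\ge\tau+2K$, the Euler--Maclaurin formula gives
\[
\zeta(s,x)=\frac{x^{1-s}}{s-1}+\frac{x^{-s}}2+\sum_{j=1}^K\frac{B_{2j}}{(2j)!}(s)_{2j-1}\,x^{1-s-2j}+O\big(\sqrt x\,(2\pi)^{-2K}\big).
\]
Here $(s)_j$ is the rising factorial, and we used $|(s)_{2K}|\le x^{2K}$. So $L(s,\chi)$ is within $\epsilon/2$ of an explicit linear combination of the sums
\begin{equation}\label{partial}
\sum_{a\in I}\chi(a)a^{-s-j},\qquad -1\le j<2K,
\end{equation}
where $I$ is $[1,N]$ or $(N,N+q]$. The coefficients are at most $\exp(\cL^{O(1)})$. It therefore suffices to compute \eqref{partial} to $\cL^{O(1)}$ binary places.

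Put
\[
J=\lceil(\log\log\tau)^{1/4}\rceil,\qquad m=\lceil(\log_2\tau)/J\rceil\ge1.
\]
Cut the integers of $I$ into $O(2^m\log N)$ intervals, each contained in $[a_0,(1+2^{-m})a_0]$, where $a_0$ is its least element. Fix one such interval $I_0$. For $a\in I_0$ write
\[
\delta=\frac a{a_0}-1\in[0,2^{-m}],\qquad \varphi(a)=-\frac t{2\pi}\log(1+\delta).
\]

Let $q'$ be the odd part of $q$, which is squarefree. Then $\chi(a)$ is the product of the Jacobi symbol $\left(\frac a{q'}\right)$ and a function of $a$ modulo $8$ \cite[Ch.~5]{davenport}. So we may fix $a\equiv r\pmod 8$ with $0\le r<8$, and replace $\chi$ by the Jacobi symbol. For $(a,q')=1$, Gauss's formula \cite[Ch.~1]{bew} reads
\[
\sum_{x\bmod q'}e(ax^2/q')=\Big(\frac a{q'}\Big)G,
\]
where $G=\sqrt{q'}$ or $i\sqrt{q'}$ according as $q'\equiv1$ or $3\pmod4$.

Consider the program with inputs $a,x,y,b,z_1,z_2,z_3$ that tests
\begin{gather*}
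a\in I_0,\qquad x,y,b<q',\\
a=r+8z_1,\qquad ax^2=y+q'z_2,\qquad ab+1=q'z_3.
\end{gather*}
We choose lengths $O(\log N)$ large enough to hold every solution and to exclude overflow in the tests. The accepted assignments correspond bijectively to the pairs $(a,x)$ with $a\in I_0$, $a\equiv r\pmod8$, $(a,q')=1$ and $0\le x<q'$. For each of them, $y$ is the residue of $ax^2$ modulo $q'$.

We extend the program to compute an integer $k$ such that
\begin{equation}\label{k}
k=\varphi(a)+O(1)
\end{equation}
on every accepted assignment. Since $\tau2^{-mJ}\le1$, the Taylor polynomial of $\varphi$ of degree $J$ in $\delta$ is accurate to $O(1)$. We evaluate it in fixed point, with $\lceil2\log_2\tau\rceil$ binary places. Multiplying $a-a_0$ by a stored approximation to $1/a_0$ and shifting gives $\delta$ to within $O(\tau^{-2})$. This has size $O(\log N)$. Horner's rule then takes $O(J)$ steps on numbers of $O(\log\tau)$ bits. The intermediate values are $O(\tau)$ because $\delta\le1/2$, so the rounding errors total $O(J/\tau)=O(1)$. A last shift gives $k$. The whole program has size
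\[
n\ll\log N+J\log\tau\ll\log q_*+J\log\tau+\log\cL.
\]

Since $k$ is an integer, we have the exact identity
\[
\sum_{\substack{a\in I_0\\a\equiv r\ (\mathrm{mod}\ 8)}}\Big(\frac a{q'}\Big)a^{-s-j}=\frac{a_0^{-s-j}}G\sum_{\text{accepted}}(1+\delta)^{-1/2-j}\,e\Big(\varphi(a)-k+\frac y{q'}\Big).
\]
By \eqref{k}, the argument of $e(\cdot)$ is $O(1)$. Replace $e(\cdot)$ by a Taylor polynomial about $0$, and replace $\varphi(a)$ and $(1+\delta)^{-1/2-j}$ by Taylor polynomials in $\delta$. As $\delta\le1/2$ and $j\ll\cL$, degrees $\cL^{O(1)}$ give the required $\cL^{O(1)}$ binary places. The summand becomes a polynomial in $(a,k,y)$ of degree $\cL^{O(1)}$. These three integers have $O(\cL)$ bits, so the coefficients may be rounded to $\cL^{O(1)}$ bits. Proposition~\ref{moments} sums this polynomial in time $2^{O(f(n))}\cL^{O(1)}$.

Adding over $I_0$, $r$ and $j$, we find that the total time is $2^{m+O(f(n))}\cL^{O(1)}$. By subadditivity,
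\[
m+f(n)\ll\frac{\log q_*}{\sqrt{\log\log q_*}}+\frac{\log\tau}J+\frac{J\log\tau}{\sqrt{\log\log\tau}}+\log\cL.
\]
The two middle terms are $\ll\log\tau/(\log\log\tau)^{1/4}$. Finally $\cL\ll\log q_*\cdot\log\tau\cdot\log(2/\epsilon)$, and powers of $\log q_*$ and $\log\tau$ are absorbed by increasing $A$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{all}]
An integer $d\le2Q$ is squarefree exactly when $d=x^2y$ has no solution with $x\ge2$. Lemma~\ref{count} decides this in time $2^{O(f(\log Q))}$. So we can list the fundamental discriminants in the window within the stated time, and apply Theorem~\ref{single} to each of them.
\end{proof}

\section{Improvements}\label{improvements}

The main remaining problem is to obtain a poly-logarithmic cost per value for $\Delta=\sqrt Q$. In the proof of Theorem~\ref{window}, the only obstacle is the term $M^{3/2}$ in \eqref{cost}. Replacing it by $M^\beta$ with $\beta\ge1$ would give windows of length $Q^{\beta/(1+\beta)}$, so $\beta=1$ would settle the problem. The exponent $3/2$ arises because the phase can be linearized only on squares of side $M^{-1/2}$, and we have not been able to lower it. A poly-logarithmic cost for $\Delta=1$ is presumably much harder. Its analogue at $s=1$ would give class numbers of imaginary quadratic fields in polynomial time.

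We have not optimized the power of the logarithm in Theorem~\ref{window}, and for $\Delta\asymp Q$ the algorithm of \cite{hiary} remains preferable. Theorem~\ref{single} inherits the very large constants of Theorem~\ref{contraction}, so its interest is at present theoretical.

\section{Lemmas}\label{lemmas}

\begin{lemma}\label{character}
Let $D\equiv\mu\pmod4$ be a fundamental discriminant, with $\mu\in\{0,1\}$, and put
\[
A_D(c)=\frac1{\sqrt c}\sum_{\substack{1\le a\le c\\(a,c)=1}}g_\mu(a,c)\,e\Big(-\frac{aD}{4c}\Big).
\]
Then $\chi(n)=\sum_{cr^2=n}A_D(c)$ for all $n\ge1$.
\end{lemma}

\begin{proof}
This is classical; compare \cite{zagier}. Let
\[
\Pi(y)=\frac{(2y+\mu)^2-D}4=y^2+\mu y-\frac{D-\mu}4,
\]
and let $\sigma(n)$ be the number of roots of $\Pi$ modulo $n$. We have
\[
\sigma(n)=\frac1n\sum_{k=1}^n\sum_{y\bmod n}e\Big(\frac{k\Pi(y)}n\Big)=\sum_{c\mid n}A_D(c),
\]
on writing $k/n$ in lowest terms. Hence $A_D$ is multiplicative, and $A_D(p^k)=\sigma(p^k)-\sigma(p^{k-1})$.

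If $p\nmid D$, then $\sigma(p^k)=1+\chi(p)$ for all $k\ge1$ by Hensel's lemma. If $p\mid D$, then $\sigma(p)=1$ and $\sigma(p^k)=0$ for $k\ge2$, because $D$ is fundamental. So the Euler factor of $\sum A_D(c)c^{-z}$ is $1+\chi(p)p^{-z}$ in the first case and $1-p^{-2z}$ in the second. In both cases it equals $(1-p^{-2z})/(1-\chi(p)p^{-z})$. Thus $\zeta(2z)\sum A_D(c)c^{-z}=L(z,\chi)$, and we compare coefficients.
\end{proof}

\begin{lemma}\label{reciprocity}
Let $S=2^{-1/2}\left(\begin{smallmatrix}1&1\\1&-1\end{smallmatrix}\right)$. Define $\rho$ multiplicatively on words by
\[
\rho(\sT)=\diag(1,i),\qquad \rho(\sT')=S\diag(1,-i)S.
\]
Then $\bg(\gamma(u,v))=\rho(\gamma)\bg(u,v)$ for every word $\gamma$ and all coprime $u,v\ge1$. Also $\|\bg(u,v)\|=\sqrt2$, and both $\rho(\gamma)$ and $\bg(u,v)$ can be computed in time polynomial in the bit lengths of their arguments.
\end{lemma}

\begin{proof}
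Since $(2y+\nu)^2\equiv\nu\pmod4$, we have $\bg(u+v,v)=\diag(1,i)\bg(u,v)$. This is the assertion for $\sT$.

The reciprocity law \cite[Theorem 1.2.2]{bew} states that for integers $a,c\ge1$ and $b$ with $ac+b$ even,
\[
\sum_{y=0}^{c-1}e^{\pi i(ay^2+by)/c}=\sqrt{c/a}\;e^{\pi i(ac-b^2)/4ac}\sum_{x=0}^{a-1}e^{-\pi i(cx^2+bx)/a}.
\]
Take $(a,b,c)=(2u,2u\nu,v)$ and split the right side by the parity of $x$. This gives
\[
\bg(u,v)=e(1/8)\,S\,\overline{\bg(v,u)}.
\]
As $S^2$ is the identity, it follows that
\[
\bg(u,u+v)=e(1/8)\,S\diag(1,-i)\,\overline{\bg(v,u)}=\rho(\sT')\bg(u,v).
\]
The general case follows by induction on the length of $\gamma$.

The Euclidean algorithm writes $\gamma$ as a product of logarithmically many powers of $\sT$ and $\sT'$. Both $\rho(\sT)$ and $\rho(\sT')$ are unitary of order $4$, with entries in $\frac12\mathbb Z[i]$. So $\rho(\gamma)$ can be computed exactly in polynomial time. The claims about $\bg(u,v)$ follow on writing $(u,v)=\gamma(1,1)$, since $\bg(1,1)=(1,i)$.
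\end{proof}

\begin{lemma}\label{interpolation}
Fix $k\ge1$ and $\delta>0$. Let $F$ be holomorphic, with $|F|\le Y$, on the set where each of $k$ complex variables is at distance less than $\delta$ from $[0,1]$. Then the polynomial interpolating $F$ at $p\ge2$ Chebyshev points in each variable differs from $F$ by $O(Ye^{-\kappa p})$ on $[0,1]^k$. Here $\kappa>0$ and the implied constant depend only on $k$ and $\delta$. The Lagrange polynomials in one variable satisfy $\sum_n|\ell_n(x)|\le p$ on $[0,1]$.
\end{lemma}

\begin{proof}
For $k=1$ see \cite[Theorems 8.2 and 15.2]{trefethen}. For larger $k$, interpolate in one variable at a time. This multiplies the error bound by at most $kp^{k-1}$, which is absorbed by decreasing $\kappa$.
\end{proof}

The next lemma is the nonuniform fast Fourier transform \cite{dr}. It includes the one-dimensional case, since one of the intervals may be a single point.

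\begin{lemma}\label{nufft}
Let $\xi_1,\dots,\xi_K\in\mathbb R^2$ and $0<\eta<1/2$, and let $\mathcal R$ be a product of two intervals of integers. Then $\sum_kb_ke(\xi_k\cdot n)$ can be computed to within $\eta\sum|b_k|$ for all $n\in\mathcal R$ in $\ll(K+|\mathcal R|)\log^{O(1)}(2|\mathcal R|/\eta)$ operations.
\end{lemma}

\begin{proof}
By changing the $b_k$ by phases and enlarging $\mathcal R$ by a factor of at most $4$, we may assume $\mathcal R=[0,N_1)\times[0,N_2)$ with $N_1,N_2$ powers of $2$. Write $\xi_{k,j}=(m_{k,j}+\delta_{k,j})/N_j$ with $m_{k,j}\in\mathbb Z$ and $|\delta_{k,j}|\le1$. Expand each $e(\delta_{k,j}n_j/N_j)$ to $O(\log(2/\eta))$ terms of its Taylor series. Each resulting term is a monomial in $n_1/N_1$ and $n_2/N_2$ times a discrete Fourier transform of size $N_1\times N_2$. The input to that transform is assembled in one pass through the $K$ coefficients.
\end{proof}

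\begin{lemma}\label{count}
The number of accepted assignments of a program of size $n$ can be computed in $2^{O(f(n))}$ bit operations.
\end{lemma}

\begin{proof}
We may assume that $n$ is large. We first turn the program into an acyclic circuit with $O(n)$ one-bit wires, in which each gate has $O(n^{3/4})$ incident wires and computes a polynomial-time function.

Consider a step whose operands and result have total length $m$. Copying the operands for later use, extending signs, writing a constant, adding, subtracting, shifting and comparing are all done by $O(m)$ gates of bounded size. For multiplication it suffices, by the use of two's complement, to multiply integers $0\le x,y<2^{r^4}$, where $r=\lceil m^{1/4}\rceil$. Write
\[
x=\sum_{j<r}x_j2^{jr^3},\qquad y=\sum_{j<r}y_j2^{jr^3},\qquad z_k=\sum_{j+l=k}x_jy_l,
\]
with digits $0\le x_j,y_j<2^{r^3}$. Then $z_k<r2^{2r^3}$. For $1\le\nu\le3r$, let $m_\nu$ be the least power of the $\nu$-th prime that is at least $2^{r^2}$. These moduli are pairwise coprime, have $O(r^2)$ bits each, and have product exceeding every $z_k$. Use four layers of gates:
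\begin{enumerate}[(1)]
\item For each digit $x_j$ or $y_j$, one gate outputs its residues modulo all the $m_\nu$.
\item For each $\nu$, one gate reads the $2r$ residues modulo $m_\nu$ and outputs all the $z_k$ modulo $m_\nu$.
\item For each $k$, one gate recovers $z_k$ by the Chinese remainder theorem.
\item A chain of gates forms $xy=\sum z_k2^{kr^3}$. The $k$-th adds $z_k$ to the incoming carry, outputs the low $r^3$ bits, and passes on the rest. Each carry is less than $2r2^{r^3}$.
\end{enumerate}
There are $O(r)$ gates with $O(r^3)$ wires each, hence $O(m)$ wires. Summing over the steps gives the required circuit.

Now make each gate a vertex whose function checks that its outputs agree with its inputs. Attach each input wire and each unused output wire to a new vertex with constant function $1$. Attach the result of each test to a new vertex that requires the bit $1$. Finally, subdivide every edge by a vertex that checks equality, which makes the graph bipartite. Each assignment of the inputs extends in exactly one way to the wires of the circuit, so the value of the network is the number of accepted assignments. The network has $O(n)$ vertices and edges, and maximum degree $O(n^{3/4})\le n^{9/10}$. Theorem~\ref{contraction} completes the proof.
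\end{proof}

\begin{thebibliography}{99}

\bibitem{bew} B. C. Berndt, R. J. Evans, and K. S. Williams, \emph{Gauss and Jacobi sums}, Wiley, 1998.

\bibitem{cdy07} E. Cand\`es, L. Demanet, and L. Ying, \emph{Fast computation of Fourier integral operators}, SIAM J. Sci. Comput. \textbf{29} (2007), 2464--2493.

\bibitem{cdy09} E. Cand\`es, L. Demanet, and L. Ying, \emph{A fast butterfly algorithm for the computation of Fourier integral operators}, Multiscale Model. Simul. \textbf{7} (2009), 1727--1750.

\bibitem{claude} Claude (Anthropic), \emph{A $2^{o(n)}$ time algorithm for 3-SAT}, preprint, October 2026.

\bibitem{davenport} H. Davenport, \emph{Multiplicative number theory}, 3rd ed., Springer, 2000.

\bibitem{dr} A. Dutt and V. Rokhlin, \emph{Fast Fourier transforms for nonequispaced data}, SIAM J. Sci. Comput. \textbf{14} (1993), 1368--1393.

\bibitem{hiary-zeta} G. A. Hiary, \emph{Fast methods to compute the Riemann zeta function}, Ann. of Math. (2) \textbf{174} (2011), 891--946.

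\bibitem{hiary} G. A. Hiary, \emph{A fast amortized algorithm for computing quadratic Dirichlet $L$-functions}, arXiv preprint, August 2016.

\bibitem{mb} E. Michielssen and A. Boag, \emph{A multilevel matrix decomposition algorithm for analyzing scattering from large structures}, IEEE Trans. Antennas Propag. \textbf{44} (1996), 1086--1093.

\bibitem{os} A. M. Odlyzko and A. Sch\"onhage, \emph{Fast algorithms for multiple evaluations of the Riemann zeta function}, Trans. Amer. Math. Soc. \textbf{309} (1988), 797--809.

\bibitem{openai} OpenAI, \emph{The exponential time hypothesis is false}, preprint, October 25, 2026, github.com/openai/math.

\bibitem{ss} C. Strassle and B. Subercaseaux, \emph{Simulating nondeterministic Turing machines in subexponential deterministic time}, arXiv:2611.11832.

\bibitem{trefethen} L. N. Trefethen, \emph{Approximation theory and approximation practice}, SIAM, 2013.

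\bibitem{vishe} P. Vishe, \emph{Rapid computation of $L$-functions for modular forms}, arXiv:1108.4887.

\bibitem{ye} X. Ye, \emph{Computing Dirichlet's primes: from Dirichlet's GRH to $N^{o(1)}$}, arXiv:2612.17764.

\bibitem{zagier} D. Zagier, \emph{Modular forms whose Fourier coefficients involve zeta-functions of quadratic fields}, Modular functions of one variable VI, Lecture Notes in Math. 627, Springer, 1977, 105--169.

\end{thebibliography}

\end{document}
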